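\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sc{\mathcal{S}}
\def\Pc{\mathbf{P}_c}
\def\eps{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Radiation Damping for Large Data and Soliton Resolution in Cubic Klein-Gordon Equations with a Generic Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Klein-Gordon equation on $\R^3$ with a Schwartz potential. Its bound states are known to decay by radiation when the data are small and a non-degeneracy condition, Fermi's Golden Rule, is assumed.

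For a residual set of potentials we remove both restrictions. In the defocusing case every finite energy solution, of any size and without symmetry, is asymptotic in the energy norm to one stationary state plus a free wave. If the linear operator is positive, every solution scatters, whatever the number of bound states. In the focusing case the same resolution holds for every bounded solution whose $L^4$ norm does not escape to infinity. The main step is a rigidity theorem: for a generic potential all localized solutions are independent of time. It rests on a Carleman estimate at high angular momentum which is uniform in time and valid across the threshold. It also implies that Fermi's Golden Rule holds at some finite order for every internal mode.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
Let $\Sc$ be the Fr\'echet space of real Schwartz functions on $\R^3$, and let $V\in\Sc$. We consider
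\begin{equation}\label{NLKG}
\partial_t^2u-\Delta u+u+V(x)u=\lambda u^3,\qquad x\in\R^3,\quad \lambda=\pm1 .
\end{equation}
Any positive mass and nonzero coupling reduce to these by scaling. Real solutions with data in $\mathcal H=H^1\times L^2$ conserve
$$
E(u)=\frac12\int\big(u_t^2+|\nabla u|^2+u^2+Vu^2\big)dx-\frac\lambda4\int u^4dx .
$$

An eigenvalue $\omega^2\in(0,1)$ of $H_0=-\Delta+1+V$ gives time-periodic solutions of the linear equation. Following an instability result of Sigal \cite{Si}, Soffer and Weinstein \cite{SW} proved that the nonlinearity damps them. If there is one eigenvalue and $3\omega>1$, the third harmonic carries energy to infinity and the amplitude decays like $t^{-1/4}$. Bambusi and Cuccagna \cite{BC} proved scattering in $\mathcal H$ for any number of eigenvalues. Lei, Liu and Yang \cite{LLY1} obtained the sharp rate $t^{-1/4N}$ when $(2N-1)\omega<1<(2N+1)\omega$, and then treated several eigenvalues \cite{LLY2}.

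These theorems share two restrictions. The data are small, and the positivity of certain damping coefficients (Fermi's Golden Rule) is a hypothesis. The question behind them is whether radiation eventually stops \emph{every} localized oscillation. For generic equations this is the soliton resolution conjecture, in the forms given by Soffer \cite{So} and by Komech and Kopylova \cite{KKo}. At large amplitude there is no normal form, and a trapping potential destroys the sign in the Morawetz identity. A localized motion could a priori be periodic, quasi-periodic or chaotic. We prove the conjecture for the defocusing equation \eqref{NLKG}, with the nonlinearity fixed and only the potential generic.

\subsection{Related Works}
Small data radiation damping has been extended to quadratic nonlinearities \cite{LP} and to lower dimensions \cite{CMS,CDKP,2D}, again under a Golden Rule hypothesis. In \cite{BC} the hypothesis is verified, for simple eigenvalues, by varying the Taylor coefficients of the nonlinearity. That freedom is absent for $u^3$.

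For large data and $V=0$, defocusing scattering is due to Brenner \cite{Br} and Ginibre--Velo \cite{GV}. Focusing scattering below the ground state is due to Ibrahim--Masmoudi--Nakanishi \cite{IMN}. With a trapping potential, Tao \cite{T2} constructed a compact attractor for radial Schr\"odinger equations in high dimensions, but did not identify it. Jia, Liu and Xu \cite{JLX} proved resolution for the radial defocusing energy-critical wave equation with a generic potential. They use channels of energy, and note that the Klein-Gordon problem, where this tool is missing, is open. For Klein-Gordon equations, global attraction is known with a damping term \cite{BRS} and for point or mean field nonlinearities \cite{KK,KKo}.

We borrow several ideas. Limit trajectories and the use of Titchmarsh's theorem come from Komech--Komech \cite{KK}. The two-sided Duhamel formula with an incoming/outgoing splitting follows Tao \cite{T1,T2}. Testing a non-radiating source against rapidly growing free waves is the method of Bl{\aa}sten--P\"aiv\"arinta--Sylvester \cite{BPS} in linear scattering. The refined profile in Section \ref{sec:damp} is modeled on Cuccagna--Maeda \cite{CM}; see also \cite{CMS}.

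\subsection{Main Result}
A \emph{stationary state} is a real $Q\in H^1$ with $H_0Q=\lambda Q^3$. A \emph{free wave} is a finite energy solution of $(\Box+1)v=0$, where $\Box=\partial_t^2-\Delta$. A set is residual if it contains a dense $G_\delta$.

\begin{thm}\label{main}
There is a residual set $\mathcal G\subset\Sc$ such that the following hold for $V\in\mathcal G$.

(i) Let $\lambda=-1$. For every solution with real data in $\mathcal H$ there are stationary states $Q_\pm$ and free waves $u_\pm$ with
\begin{equation}\label{resolution}
\lim_{t\to\pm\infty}\big\|(u,\partial_tu)(t)-(Q_\pm,0)-(u_\pm,\partial_tu_\pm)(t)\big\|_{\mathcal H}=0 .
\end{equation}

(ii) Let $\lambda=1$. A real solution on $[0,\infty)$ has such a resolution as $t\to+\infty$ if and only if it is bounded in $\mathcal H$ and
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{t\to+\infty}\|u(t)\|_{L^4(|x|>R)}=0 .
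\end{equation}
\end{thm}

The setting of \cite{SW,BC,LLY1,LLY2} is $H_0>0$. There we obtain scattering.

\begin{cor}\label{cor}
Let $V\in\mathcal G$ and $H_0>0$. If $\lambda=-1$, then \eqref{resolution} holds with $Q_\pm=0$ for all data in $\mathcal H$. If $\lambda=1$, it holds with $Q_\pm=0$ throughout the potential well
\begin{equation}\label{well}
E(u)<d,\qquad \|u(0)\|_4^4<4d,\qquad\text{where}\quad d=\inf_{0\ne\phi\in H^1}\frac{\jb{H_0\phi,\phi}^2}{4\|\phi\|_4^4}.
\end{equation}
\end{cor}

The core of the proof is the following rigidity theorem. Let $\mathcal L_n(V)$ be the set of complex-valued solutions of \eqref{NLKG} on $\R^{1+3}$ whose weak derivatives satisfy
\begin{equation}\label{loc}
|\partial_t^j\partial_x^\alpha u(t,x)|\le n\jb{x}^{-7/5-|\alpha|},\qquad j+|\alpha|\le100 .
\end{equation}
The nonlinearity is still $u^3$. We call $u$ \emph{localized} if it lies in some $\mathcal L_n(V)$.

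\begin{thm}\label{rigid}
For $V$ in a residual subset of $\Sc$, every localized solution is independent of $t$.
\end{thm}

\begin{rem}
By Theorem \ref{main}, for $V\in\mathcal G$ and either sign of $\lambda$, every real solution that is periodic or almost periodic in $\mathcal H$ is stationary. No spectral or Golden Rule condition is assumed. The ones we need are proved for $V\in\mathcal G$ in Section \ref{sec:FGR}.
\end{rem}

\begin{rem}
We do not decide whether a given potential belongs to $\mathcal G$, and our perturbations are not radial. We prove no pointwise decay rate, although the internal modes are shown to lie in $L^p_t$ for some $p<\infty$. For $\lambda=1$ we do not describe solutions that send solitons to infinity.
\end{rem}

\subsection{Outline of Proof}
By Baire's theorem, Theorem \ref{rigid} reduces to finding small perturbations $W$ of a given $V_0\in C_c^\infty$ for which all of $\mathcal L_n(V_0+W)$ is almost stationary. We place $W$ in $|x|\ge2R$ and give it an angular momentum of size $L\gg R$. A localized solution does not radiate, so $\lambda u^3-Vu$ is orthogonal to the free waves of angular momentum about $L$. If $Wu$ dominates this relation, the time frequencies $|\nu|>2$ of $u$ are $O(L^{-c})$ near the support of $W$.

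To show that $Wu$ dominates, we need the component of $u$ of angular momentum $\ell$ to decay like $r^{-\ell-1}$, with control of the constants in $\ell$. The spectrum of $u$ may reach the threshold $\nu=\pm1$, so exponential decay is not available. In three dimensions the cubic term is exactly critical for these weights, and each interaction costs a factor $\log L$. Lemma \ref{carl1} involves no further loss. Each interaction also gains $R^{-2}$, so we may take $L\approx e^{R^{3/2}}$. The high frequencies of $u$ are then smaller than any exponential in $R$. A quantitative Titchmarsh argument extends this to all nonzero frequencies, and a second Carleman estimate carries the smallness inwards.

Rigidity is used twice. Weak limits of a solution as $t\to\infty$ are localized, so the solution converges locally to a stationary state $Q$. Moreover, if no harmonic of an internal mode of $Q$ radiated, the harmonics would sum to a complex periodic localized solution. Thus a Golden Rule of finite order holds, and this upgrades local convergence to \eqref{resolution}.

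\subsection{Structure of the Paper}
Section \ref{sec:pre} lists the known results we use. Sections \ref{sec:carl} and \ref{sec:rigid} prove Theorem \ref{rigid}. Section \ref{sec:FGR} defines $\mathcal G$ and derives the Golden Rule. Section \ref{sec:asy} proves local convergence, and Section \ref{sec:damp} proves convergence in energy. Section \ref{sec:proof} concludes. The appendix contains bounds on Bessel functions.

\subsection{Notations}
We write $r=|x|$, $\hat x=x/r$, $\jb x=(1+r^2)^{1/2}$ and $B_0=(1-\Delta)^{1/2}$. The symbols $\lesssim$ and $\approx$ have their usual meaning. We fix an even $\chi\in C_c^\infty((-1.1,1.1);[0,1])$ equal to $1$ on $[-1,1]$, and put $S_a=\chi(D_t/a)$. The variable dual to $t$ is $\nu$, and $k=\sqrt{\nu^2-1}\in[0,\infty)\cup i[0,1]$. For a multiplier $m(\nu)$, $\|m\|_{\mathcal A}$ is the $L^1$ norm of its kernel. It bounds $m(D_t)$ on vector-valued $L^\infty_t$.

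\section{Preliminary}\label{sec:pre}
Let $U\in\Sc$ and $H=-\Delta+1+U$. Let $\Pc$ be the projection on the continuous spectrum and $B=(H\Pc)^{1/2}$. The threshold is \emph{regular} if $(-\Delta+U)\varphi=0$ has no nonzero solution in $\dot H^1$.

\subsection{Linear Dispersive Estimates}
\begin{lem}
If the threshold is regular, in particular if $U=0$, then
\begin{gather}
\|e^{itB}B^{-1}\Pc g\|_8\lesssim\min(|t|^{-9/8},|t|^{-3/8})\|g\|_{W^{1,8/7}},\label{disp}\\
\|e^{itB}B^{-1}\Pc g\|_{L^2_tL^8_x}\lesssim\|g\|_2,\qquad \Big\|\int e^{isB}\Pc h\,ds\Big\|_2\lesssim\|h\|_{L^2_tW^{1,8/7}} .\label{str}
\end{gather}
For $\sigma>1$ and $s\in\R$,
\begin{equation}\label{local}
\int_\R\|\jb x^{-\sigma}e^{itB_0}\jb x^{-\sigma}\|_{H^s\to H^s}dt<\infty,\qquad \|\jb x^{-\sigma}e^{itB_0}g\|_{L^2_tH^s}\lesssim\|g\|_{H^s}.
\end{equation}
\end{lem}
For $U=0$, \eqref{disp} is classical \cite{Br,GV}, and \eqref{str} follows by $TT^*$. Both pass to $H$ by the $W^{j,p}$ boundedness of the wave operators \cite{Ya}. The first norm in \eqref{local} is $O(\jb t^{-\sigma'})$ for $\sigma'<\min(\sigma,3/2)$, by dispersion at low frequency and non-stationary phase at high frequency. The second bound follows by $TT^*$.

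\subsection{Resolvents and Eigenfunctions}
\begin{lem}\label{spec}
(i) $H$ has no eigenvalue in $(1,\infty)$. For complex Schwartz $f$, the density $\varrho_\nu(f)=\jb{\delta(B-\nu)\Pc f,f}\ge0$ is continuous in $\nu>1$. It vanishes at $\nu$ if and only if $f=(H-\nu^2)\phi$ with $\phi$ Schwartz.

(ii) An $L^2$ eigenfunction with eigenvalue $1-\kappa^2$, $\kappa\ge0$, is $O(e^{-ar})$ for every $a<\kappa$ and for no $a>\kappa$. It is Schwartz if $\kappa>0$.

(iii) For Schwartz $\phi$ and $k,s\ge1$, $k\|\jb x^s\phi\|_2\le C_s\|\jb x^{s+1}(\Delta+k^2)\phi\|_2$.
\end{lem}
\begin{proof}
Part (ii) follows from \cite{FH} and elliptic regularity. Part (iii) is \cite[Proposition 14.7.1]{Ho}, used with two different origins. The first two claims of (i) are in \cite{Ag}, and the ``if'' part follows from them. Suppose $\varrho_\nu(f)=0$, and let $\phi=(H-\nu^2-i0)^{-1}f$. Then $g=f-U\phi$ is Schwartz, $\phi=(-\Delta-k^2-i0)^{-1}g$, and $\operatorname{Im}\jb{\phi,g}=0$. So $\hat g$ vanishes on $|\xi|=k$, and $\phi$ is Schwartz.
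\end{proof}
Stationary states decay exponentially and are Schwartz. Hence (ii) applies to them with $\kappa=1$.

\subsection{Global Well-Posedness and Free Scattering}
Equation \eqref{NLKG} is locally well posed in $\mathcal H$. If $\lambda=-1$, all solutions are global and bounded, because $|\int Vu^2|\le\|V\|_2\|u\|_4^2$.

Let $\lambda=1$ and $H_0>0$. If $\|\phi\|_4^4\le4d$, then $\jb{H_0\phi,\phi}\ge\|\phi\|_4^4$. As in \cite{PS}, it follows that \eqref{well} is invariant, and that such solutions are global with
\begin{equation}\label{coercive}
\|u\|_4^4\le\jb{H_0u,u}+2\|u_t\|_2^2\le4E(u).
\end{equation}

\begin{thm}[\cite{Br,GV,IMN}]\label{free}
Let $V=0$. If $\lambda=-1$, or if $\lambda=1$ and \eqref{well} holds, then a solution with data in $\mathcal H$ is asymptotic in $\mathcal H$ to free waves as $t\to\pm\infty$.
\end{thm}

\section{Carleman Estimates}\label{sec:carl}
\subsection{Spherical Harmonics}
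Give $S^2$ its probability measure, and let $\Pi_\ell$ project on harmonics of degree $\ell$. Define
$$
|u|_\ell(r)=(2\ell+1)^2\sup_t\|\Pi_\ell u(t,r\,\cdot)\|_{L^2(S^2)} .
$$
A harmonic $g$ of degree $b$ satisfies $\|g\|_\infty\le\sqrt{2b+1}\|g\|_2$. Its product with a harmonic of degree $a\ge b$ contains only the $2b+1$ degrees with $|\ell-a|\le b$. Therefore, if $w_\ell>0$ is nondecreasing and $w_{a+b}\le w_aw_b$,
\begin{equation}\label{alg}
\sum_\ell w_\ell|uv|_\ell\le4\sum_\ell w_\ell|u|_\ell\ \sum_\ell w_\ell|v|_\ell .
\end{equation}

\subsection{An Estimate Uniform in Time}
Put $\zeta(s)=\int_s^\infty(\sigma^{-2}-1)_+^{1/2}d\sigma$. Then $e^{-\zeta(s)}\approx\min(s,1)$, $\zeta(ss')\ge\zeta(s)+\zeta(s')$ for $s,s'\le1$, and
\begin{equation}\label{zeta}
\zeta(r/\Lambda)-\zeta(\rho/\Lambda)=\int_r^\rho(s^{-2}-\Lambda^{-2})_+^{1/2}ds .
\end{equation}

\begin{lem}\label{carl1}
Let $u$ satisfy \eqref{loc} and let $F=(\Box+1)u$. For $\ell\ge1$ and $0<r\le\Lambda$,
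$$
r|u|_\ell(r)\le C\int_0^\infty e^{\ell[\zeta(r/\Lambda)-\zeta(\rho/\Lambda)]}|F|_\ell(\rho)\,\rho^2d\rho
$$
with an absolute constant $C$. If $r\le\Lambda/2$, then $C$ may be replaced by $C\ell^{-1/6}$.
\end{lem}

\begin{proof}
\textbf{(Step 1: reductions.)} The kernel is bounded in $\rho$. Multiplying $u$ by $\chi(|x|/A)$ creates a commutator $O(A^{-17/5})$ on $|x|\approx A$, whose contribution vanishes as $A\to\infty$. A wide cutoff in time is then harmless too. So we may assume that $u$ has compact support.

Let $N=\ell+\frac12$. If $\Lambda>2Nr$, replacing $\Lambda$ by $2Nr$ increases the kernel by at most a bounded factor, by \eqref{zeta}. Thus we may assume $k_0:=N/\Lambda\in[1/(2r),N/r]$.

\textbf{(Step 2: a left inverse.)} Let $y$ and $f$ be the Fourier transforms in time of $r\Pi_\ell u$ and $r\Pi_\ell F$. Then $-y''+(\ell(\ell+1)r^{-2}-k^2)y=f$. Let $j,h$ be the Riccati--Bessel functions of the appendix, and
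$$
G(k)=k^{-1}j(kr_<)h(kr_>),\qquad r_<=\min(r,\rho),\quad r_>=\max(r,\rho).
$$
Since $y$ has compact support, $y(r)=\int Gf\,d\rho$ and $\int j(k\rho)f\,d\rho=0$. Choose a smooth cutoff $\theta(k)$ which is $0$ for imaginary $k$ and for $k\le k_0$, is $1$ for $k\ge k_1:=k_0(1+1/N)$, and has $|k\theta'|\lesssim N$. Then
$$
y(r)=\int_0^\infty m f\,d\rho,\qquad m=G(k)-\theta(k)\,k^{-1}h(kr)j(k\rho).
$$
By \eqref{B3} it suffices to prove
\begin{equation}\label{mult}
\|m\|_{\mathcal A}\lesssim N^{-1/6}\rho\,\Theta,\qquad \Theta:=|h(k_0r)|/|h(k_0\rho)| .
\end{equation}
By \eqref{B1}, $\Theta\ge\min(1,\rho/r)^\ell$. Hence $G(0)=r_<^{\ell+1}r_>^{-\ell}/(2N)\le\rho\Theta/N$.

We decompose $m$ smoothly into dyadic blocks $K/2\le|k|\le2K$. A block has $\nu$-measure $O(K^2/\jb K)$, and $|dk/d\nu|\lesssim\jb K/K$ on it. The inequality $\|g\|_{\mathcal A}^2\lesssim\|g\|_2\|\partial_\nu g\|_2$ therefore gives, for $D\ge1$, the rule
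\begin{equation}\label{rule}
|m|\le A,\quad|k\partial_km|\le AD\ \text{ on a block}\quad\Longrightarrow\quad\|m_{\rm block}\|_{\mathcal A}\lesssim A\sqrt D .
\end{equation}

\textbf{(Step 3: $|k|\le1/(2r_>)$.)} Here $m=G$. By \eqref{B0}, $G$ is holomorphic and $O(G(0))$ for $|k|\le1/r_>$. So \eqref{rule} applies to $G-G(0)$ with $A\lesssim G(0)Kr_>$ and $D=1$. A smooth cutoff to this region has bounded $\mathcal A$ norm. The total contribution is $O(G(0))$.

\textbf{(Step 4: $k=i\kappa$, $\kappa\gtrsim1/r_>$.)} By \eqref{B4}, we may take $A\lesssim G(0)\min(1,N/(Kr_>))$ and $D=1$. The sum over blocks is $O(G(0)\log 2N)$.

\textbf{(Step 5: real $k\gtrsim1/r_>$.)} With $p$ as in \eqref{B2}, we claim
\begin{equation}\label{mreal}
|m|\lesssim\Theta\,p(k\rho)/k,\qquad |k\partial_km|\lesssim(N+k\rho)\,\Theta\,p(k\rho)/k .
\end{equation}
Let $\rho\le r$. Then $m=(1-\theta)k^{-1}j(k\rho)h(kr)$ is supported in $k\le k_1\le2N/r$. By \eqref{B1}, $|h(kr)/h(k\rho)|$ is nondecreasing in $k$, and it is at most $e\Theta$ at $k_1$.

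Let $\rho>r$. Then $|G|\lesssim p(kr)/k\le\Theta p(k\rho)/k$. The same ratio is now nonincreasing in $k$, so it is at most $\Theta$ on the support of $\theta$. In both cases \eqref{B2} gives \eqref{mreal}.

There are $O(\log2N)$ nonzero blocks with $K\rho\le N/4$. Each contributes $O(\Theta\rho N^{-1/2})$. A block with $K\rho>N/4$ contributes $O(\Theta\rho N^{1/3}(K\rho)^{-1/2})$. Summing proves \eqref{mult}.
\end{proof}

For $1\le R\le\Lambda/2$ define
$$
\beta(r)=e^{\zeta(R/\Lambda)-\zeta(r/\Lambda)},\qquad \vartheta(r)=\max(1,r/\Lambda)^{1/4}.
$$
The function $\beta$ is bounded and nondecreasing, $\beta(R)=1$, and $\vartheta\beta\lesssim r/R$.

\begin{cor}\label{carl1b}
For real $q$ with $1\le q\le\ell$ and all $r>0$,
$$
r\vartheta(r)\beta(r)^q|u|_\ell(r)\le C\int_0^\infty\vartheta\beta^q|F|_\ell\,\rho^2d\rho .
$$
If $q=\ell$ and $r\le\Lambda/2$, then $C$ may be replaced by $C\ell^{-1/6}$.
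\end{cor}
\begin{proof}
For $r\le\Lambda$, define $\Lambda'\in[r,\Lambda]$ by $\ell^2(r^{-2}-\Lambda'^{-2})=q^2(r^{-2}-\Lambda^{-2})$. Then
$$
\ell^2(s^{-2}-\Lambda'^{-2})-q^2(s^{-2}-\Lambda^{-2})=(\ell^2-q^2)(s^{-2}-r^{-2}).
$$
By \eqref{zeta}, the kernel of Lemma \ref{carl1} with parameter $\Lambda'$ is at most $(\beta(\rho)/\beta(r))^q$, both for $\rho<r$ and for $\rho>r$.

For $r>\Lambda$, use the lemma with parameter $r$. Its kernel is $e^{-\ell\zeta(\rho/r)}$, and $\ell\zeta(\rho/r)\ge q\zeta(\rho/\Lambda)+\zeta(\max(\rho,\Lambda)/r)$. The first term produces $(\beta(\rho)/\beta(r))^q$. The second produces a factor $\lesssim\vartheta(\rho)/\vartheta(r)$.
\end{proof}

\subsection{An Estimate with Exponential Weights}
\begin{lem}\label{carl2}
Let $\varpi=(1+t^2/(T^2+r^2))^{-1/2}$, where $T$ is a large absolute constant. Let $v\in C^2(\R^{1+3})$ be bounded with its derivatives and compactly supported in $x$. Then, uniformly in $\gamma\ge7/5$,
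$$
\gamma^{3/2}\|\jb x^{-1/2}e^{\gamma r}\varpi v\|_{L^2_{t,x}}\lesssim\|e^{\gamma r}\varpi(\Box+1)v\|_{L^2_{t,x}} .
$$
\end{lem}
\begin{proof}
Take $v$ real. Put $\psi=re^{\gamma r}\varpi v$ and
$$
f=re^{\gamma r}(\Box+1)(\varpi v)=\psi_{tt}-\psi_{rr}+2\gamma\psi_r-(\gamma^2-1)\psi-r^{-2}\Delta_{S^2}\psi .
$$
Norms are in $L^2(dt\,dr\,d\hat x)$. Multiply by $\psi_r$ and integrate. The boundary term at $r=0$ is nonnegative, so
$$
\gamma\|\psi_r\|^2+\|r^{-3/2}\nabla_{S^2}\psi\|^2\lesssim\gamma^{-1}\|f\|^2 .
$$
Next multiply by $-b^2\psi$, where $b=(1+r)^{-1/2}$. This gives
$$
\|b\psi_t\|^2+(\gamma^2-1)\|b\psi\|^2\lesssim\gamma^{-1}\|f\|^2+(\|f\|+\gamma\|\psi_r\|)\|b\psi\| .
$$
With Hardy's inequality we obtain $\gamma\|b\psi\|+\|b\psi_t\|+\|\psi_r\|+\|\psi/r\|\lesssim\gamma^{-1/2}\|f\|$. Finally $|[\Box,\varpi]v|\lesssim(T+r)^{-1}(|\varpi v|+|\partial_{t,r}(\varpi v)|)$. Since $(T+r)^{-1}\le T^{-1/2}b$, this term is absorbed for large $T$.
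\end{proof}

\section{Rigidity of Localized Solutions}\label{sec:rigid}
Fix $n$ and a real $V_0\in C_c^\infty$. In this section constants may depend on $n$ and $V_0$, but not on the large parameter $R$ or on the solution.

\subsection{The Perturbation}
Set
$$
L=\lceil e^{R^{3/2}}\rceil,\qquad\Lambda=L^3,\qquad\eps=1/200,\qquad a_0=L^{-3/2-7\eps}.
$$
By \eqref{zeta},
\begin{equation}\label{beta}
\beta(r)^\ell\approx(r/R)^\ell\qquad\text{for }r\le L^2,\ \ell\le3L .
\end{equation}
Choose points $x_i=r_i\hat x_i$, $1\le i\le CL^{6\eps}$, which form an $L^{-\eps}$-dense subset of $\{2R\le|x|\le L^\eps\}$. Put $L_i=L+i\lceil\sqrt L\rceil\le2L$. Let $Z_i(\hat x)$ be the Legendre polynomial of degree $L_i$ evaluated at $\hat x\cdot\hat x_i$. Thus $Z_i(\hat x_i)=1$ and $\|Z_i\|_2=(2L_i+1)^{-1/2}$. Fix $0\le b\in C_c^\infty(0,1)$ with integral $1$, and define
$$
W=\sum_iW_i,\qquad W_i(x)=a_0\,(R/r_i)^{L_i}\,r^{-2}L^2b\big(L^2(r-r_i)\big)Z_i(\hat x).
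$$
Since $(R/r_i)^{L_i}\le2^{-L}$, we have $W\to0$ in $\Sc$ as $R\to\infty$, and $|W|\le e^{-3R}$. By \eqref{beta},
\begin{equation}\label{W}
\int\sum_\ell\beta^\ell|W|_\ell\,\rho^2d\rho\lesssim L^{-\eps}.
\end{equation}
From now on $V=V_0+W$, $u\in\mathcal L_n(V)$ and $F=\lambda u^3-Vu$. Rotation fields preserve the decay in \eqref{loc}, so
\begin{equation}\label{F}
\sum_\ell\jb\ell^{10}|F|_\ell(r)\lesssim\jb r^{-21/5}.
\end{equation}

\begin{lem}\label{ang}
We have $\sum_{\ell\ge1}\int\beta^\ell|F|_\ell\,\rho^2d\rho\lesssim1$ and
$$
\sum_{\ell\ge0}\jb\ell^{1/6}\beta(r)^\ell|u|_\ell(r)\lesssim1/r\qquad\text{for }R\le r\le\Lambda/2 .
$$
\end{lem}
\begin{proof}
For real $q\ge1$ let
$$
Y_q=\sum_{\ell\ge1}\int_0^\infty\vartheta\beta^{\min(\ell,q)}|F|_\ell\,\rho^2d\rho .
$$
By \eqref{F} this is finite and continuous in $q$. Since $\vartheta\beta\lesssim\rho/R$, we have $Y_1\lesssim1/R$. The region $\rho\le R$, where $\beta\le1$, contributes $O(1/R)$ for every $q$.

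For $\rho\ge R$ the weights $\beta^{\min(\ell,q)}$ are admissible in \eqref{alg}, and $V_0=0$. Corollary \ref{carl1b} gives $\sum_{\ell\ge1}\beta^{\min(\ell,q)}|u|_\ell\lesssim Y_q/(\rho\vartheta)$. Also $|u|_0\lesssim\rho^{-7/5}$, and $(\Pi_0u)^3$ has no component with $\ell\ge1$. Hence, using \eqref{W},
\begin{align*}
Y_q&\lesssim\frac1R+\int_R^\infty Y_q\Big(\frac{Y_q^2}{\rho^2\vartheta^2}+\rho^{-14/5}\Big)\rho\,d\rho+L^{-\eps}(1+Y_q)\\
&\lesssim R^{-1}+R^{3/2}Y_q^3+R^{-4/5}Y_q .
\end{align*}
A continuity argument gives $Y_q\lesssim1/R$ for all $q$. Let $q\to\infty$ and apply the last statement of Corollary \ref{carl1b}.
\end{proof}

\subsection{Smallness of the Nonzero Frequencies}
\begin{lem}\label{high}
For $|x|\ge2R$ and all $t$, $|(1-S_2)u|\lesssim L^{-\eps}\log L$.
\end{lem}
\begin{proof}
\textbf{(Step 1: absence of radiation.)} Let $K\in[2,L^\eps]$ be dyadic and $g(\nu)=\chi(\nu/2K)-\chi(\nu/K)$. On its support $k\ge1$ and $k\approx K$. Let $\mathcal J_\ell$ be as in \eqref{B5}. For $L/2\le\ell\le3L$ define
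$$
T_\ell f=\int_0^\infty(\rho/R)^\ell\,\big[g\,\mathcal J_\ell(k\rho)\big](D_t)\,\Pi_\ell f(\cdot,\rho\,\cdot)\,\rho^2d\rho .
$$
This is a function on $\R\times S^2$, and we write $|T_\ell f|_\ell$ as before. By \eqref{rule}, \eqref{beta} and \eqref{B6}, the multiplier $(\rho/R)^\ell g\mathcal J_\ell(k\rho)$ has $\mathcal A$ norm $\lesssim\beta^\ell$ for $\rho\le L^2$. For $\rho\ge L^2$ its norm is at most $(CL)^\ell\le L^{-1}\beta^\ell$. In particular it is bounded in $\rho$. So the cutoff argument and the relation $\int j(k\rho)f\,d\rho=0$ in the proof of Lemma \ref{carl1} give $T_\ell F=0$.

Thus $T_\ell(Wu)=T_\ell(\lambda u^3-V_0u)$. We estimate the right side by \eqref{F} for $\rho\le R$, and by the first bound of Lemma \ref{ang} for $\rho\ge L^2$. In between, one factor of $u^3$ must have degree at least $L/6$. So \eqref{alg} and Lemma \ref{ang} give $\sum_{\ell\ge L/2}\beta^\ell|u^3|_\ell\lesssim L^{-1/6}\rho^{-3}$. We conclude that
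$$
|T_\ell(Wu)|_\ell\lesssim L^{-1/6}\log L .
$$

\textbf{(Step 2: one point at a time.)} Fix $i$, and let $d_i$ be the least integer with $(r_i/R)^{d_i}\ge L^\eps$. Then $d_i\lesssim\log L$ and $(r_i/R)^{d_i}\le L^{2\eps}$. Let $|\ell-L_i|\le d_i$. Only components of $u$ of degree at least $\sqrt L/2$ enter $\Pi_\ell((W-W_i)u)$. By \eqref{alg}, \eqref{W} and Lemma \ref{ang}, their contribution is $O(L^{-1/12})$. Hence $|T_\ell(W_iu)|_\ell\lesssim L^{-1/12}$.

On the support of $W_i$ we have $|\rho-r_i|\le L^{-2}$, $(\rho/r_i)^\ell=1+O(L^{-1})$, and $\|g(\mathcal J_\ell(k\rho)-1)\|_{\mathcal A}\lesssim L^{4\eps-1}$. Put $\phi=g(D_t)u(\cdot,r_i\,\cdot)$. Then, in $L^\infty_tL^2(S^2)$,
$$
T_\ell(W_iu)=a_0(r_i/R)^{\ell-L_i}\big[\Pi_\ell(Z_i\phi)+O(L^{-1})\big].
$$
Therefore
$$
|\Pi_\ell(Z_i\phi)(\hat x_i)|\lesssim L^{1/2}\big(a_0^{-1}L^{2\eps}L^{-2-1/12}+L^{-1}\big)\lesssim L^{9\eps-1/12}.
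$$
The degrees with $|\ell-L_i|>d_i$ involve only $\Pi_m\phi$ with $m\ge|\ell-L_i|$. For these $\sqrt{2\ell+1}\|Z_i\|_2\le\sqrt{2m+1}$, so
$$
\sum_{|\ell-L_i|>d_i}|\Pi_\ell(Z_i\phi)(\hat x_i)|\lesssim\sum_{m>d_i}|u|_m(r_i)\lesssim\beta(r_i)^{-d_i}\lesssim L^{-\eps}.
$$
Summing over all $\ell$ and using $Z_i(\hat x_i)=1$, we get $|g(D_t)u(t,x_i)|\lesssim L^{-\eps}$.

Now sum over $K$. Frequencies above $L^\eps$ contribute $O(L^{-\eps})$ because $u_t$ is bounded. Since $\nabla u$ is bounded, the estimate extends from the $x_i$ to $2R\le|x|\le L^\eps$. For $|x|\ge L^\eps$ it follows from \eqref{loc}.
\end{proof}

Call a function \emph{negligible} if it is $O(e^{-cR^{3/2}})$ on $\R\times\{|x|\ge2R\}$ for some $c>0$. Write $v_a=(1-S_a)u$.

\begin{lem}\label{tit}
For each fixed $a>0$, $v_a$ and its derivatives up to order two are negligible, with constants depending on $a$.
\end{lem}
\begin{proof}
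If $v_a$ is negligible, so are its derivatives, by interpolation with \eqref{loc}. So is $v_{a'}=(1-S_{a'})v_a$ for $a'\ge2a$. By Lemma \ref{high} it suffices to pass from $a$ to $a/2$.

The function $\lambda(1-S_a)(u^3)=(\Box+1+V)v_a$ is negligible. Fix $|x|\ge2R$. The functions $f=S_au$ and $f_1=S_a(u^3)$ are entire in $t$ of exponential type $1.1a$. On $\R$ they are bounded, and $|f^3-f_1|\lesssim\delta:=e^{-cR^{3/2}}$. Hence
$$
|f(t\pm iy)|^3\lesssim e^{1.1ay}+\delta e^{3.3ay},\qquad y>0.
$$
Choose $y$ with $e^{2.2ay}=1/\delta$. Then $|f(t\pm iy)|\lesssim e^{0.37ay}$. The multipliers $1_{\pm\nu>0}(1-\chi(2\nu/a))e^{-y|\nu|}$ have $\mathcal A$ norm $O(e^{-ay/2})$. Applying them to $f(\cdot\mp iy)$ gives $|(1-S_{a/2})f|\lesssim e^{-0.13ay}$, which is a positive power of $\delta$. Since $u-f$ is negligible, so is $v_{a/2}$.
\end{proof}

\subsection{Propagation to the Interior}
Let $\theta_R(x)=\theta(r-2R)$, where $\theta$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We apply Lemma \ref{carl2} to time translates of $\theta_Rv_a$. For fixed $a$ and $\gamma$, the region $r\ge2R$ contributes $o(1)$ to its right side as $R\to\infty$, by Lemma \ref{tit}.

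\begin{lem}\label{expdecay}
$|u(t,x)|\lesssim e^{-r/2}$ for $r\le2R+2$.
\end{lem}
\begin{proof}
Let $v=v_{1/10}$ and $w=u-v$. A bar denotes the supremum in $t$ of the modulus. Put $\tau(x)=e^{-\min(r,2R)/2}$ and $A=\sup\bar v/\tau$.

We have $(1-\Delta)w=-w_{tt}+S_{1/10}F$. Bernstein's inequality gives $|w_{tt}|\le\bar w/50$. Outside a fixed ball, $|S_{1/10}F|\le\bar u/50$. The kernel $e^{-r}/4\pi r$ is positive and maps $\tau$ to at most $4\tau$. Thus $\sup\bar w/\tau\le\frac8{50}\sup\bar w/\tau+\frac4{50}A+C$, and $\bar u\lesssim(1+A)\tau$.

It remains to bound $A$. Assume $A\ge1$, and choose $(t_0,x_0)$ with $\mu:=|v(t_0,x_0)|\ge A\tau(x_0)/2$. By Lemma \ref{tit}, $r_0=|x_0|\le2R$. Also $\log A\lesssim\jb{r_0}$. For $r\le2R$ we have $|(\Box+1)v|\lesssim\min(1,A^3e^{-3r/2})$. Since $\int\varpi^2dt\lesssim\jb r$, the right side of Lemma \ref{carl2} with $\gamma=7/5$ is $\lesssim\jb{r_0}^{3/2}A^{14/5}$.

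Let $\mathcal B$ be the unit ball of $\R^{1+3}$ centered at $(t_0,x_0)$. Interpolating with the $100$ bounded derivatives of $v$, we find
$$
\mu^{1.02}\lesssim\|v\|_{L^2(\mathcal B)}\lesssim\jb{r_0}^2A^{14/5}e^{-7r_0/5}\lesssim\jb{r_0}^2\mu^{2.8}.
$$
But $\mu\lesssim\jb{r_0}^{-1.4}$, and $1.78\cdot1.4>2$. So $r_0\lesssim1$ and $A\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\mathcal F_n$ be the set of $V$ for which some $u\in\mathcal L_n(V)$ has $\sup|u_t|\ge1/n$. It is closed, by \eqref{loc}, time translation and the Arzel\`a--Ascoli theorem. We show that it has empty interior.

Otherwise its interior contains some $V_0\in C_c^\infty$. For all large $R$ there is then $u=u_R\in\mathcal L_n(V_0+W)$ with $\sup|u_t|\ge1/n$. Define
$$
\|v\|_\gamma=\sup_{t_0}\|e^{\gamma r}\varpi(t-t_0,x)v\|_{L^2(r\le2R+1)},\qquad\Sigma(\gamma)=\sup_{a>0}\,\limsup_{R\to\infty}\|v_a\|_\gamma .
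$$
The operators $S_a$ are bounded in these norms, uniformly in $a$ and $\gamma$. The function $\Sigma$ is nondecreasing, and $\Sigma(2/5)<\infty$ by Lemma \ref{expdecay}.

The operator $1-S_a$ annihilates $S_{a/4}u$ and its cube. Therefore
$$
(\Box+1)v_a=(1-S_a)\big[\lambda\big(u^3-(S_{a/4}u)^3\big)-Vv_{a/4}\big].
$$
For $r\le2R+1$ the bracket is $O(e^{-r}|v_{a/4}|)$, uniformly in $a$. Lemma \ref{carl2} with exponent $\gamma+1$ gives
$$
\Sigma(\gamma+\tfrac12)\le C(\gamma+1)^{-3/2}\Sigma(\gamma),\qquad\gamma\ge2/5 .
$$
Thus $\Sigma$ is finite and tends to zero. Being nondecreasing, it vanishes.

By interpolation, $\partial_tv_a\to0$ as $R\to\infty$ for each $a$, uniformly in $t$ and locally uniformly in $x$. Moreover $|\partial_tS_au|\lesssim a$ and $|u_t|\le n\jb x^{-7/5}$. Hence $\sup|u_t|\to0$, a contradiction. The complement of $\bigcup_n\mathcal F_n$ is the required set.
\end{proof}

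\section{Generic Spectrum and Fermi's Golden Rule}\label{sec:FGR}
For a stationary state $Q$ let $H_Q=-\Delta+1+U$, where $U=V-3\lambda Q^2$. Let $\omega_1^2,\dots,\omega_J^2$ be its eigenvalues in $(0,1)$, with multiplicity and with $\omega_j>0$. Let $\varphi_j$ be corresponding real orthonormal eigenfunctions.

\begin{defn}
$Q$ is \emph{non-resonant} if (a) $H_Q$ is invertible, (b) its threshold is regular, and (c) $1,\omega_1,\dots,\omega_J$ are linearly independent over $\mathbb Q$.
\end{defn}

\begin{prop}\label{generic}
For $V$ in a residual set, all stationary states are non-resonant.
\end{prop}
\begin{proof}
\textbf{(Condition (a).)} For $Q=0$ it holds on an open dense set, as one sees by adding small multiples of a positive Schwartz function.

Let $Q_*\ne0$ be stationary for $V_*$. By unique continuation, $Q_*\psi\not\equiv0$ for $0\ne\psi\in\ker H_{Q_*}$. So there is a finite dimensional $X\subset\Sc$ such that $(W,\phi)\mapsto WQ+H_Q\phi$ maps $X\times H^2$ onto $L^2$ for $(V,Q)$ near $(V_*,Q_*)$. Take a small closed neighborhood $\mathcal O$ of $(V_*,Q_*)$ in the set of stationary pairs. Since $H_{Q_*}$ is Fredholm, the projection $\mathcal O\to\Sc$ is proper. The set of $V$ having a degenerate state in $\mathcal O$ is therefore closed. By Sard's theorem it meets every $V+X$ in a null set, so it is nowhere dense. Countably many $\mathcal O$ cover all pairs with $Q\neq 0$.

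\textbf{(Conditions (b) and (c).)} The pairs satisfying (a) are covered by countably many branches $V\mapsto Q(V)$, defined on open sets and analytic along lines. Fix one branch. The derivative of $U$ in the direction $W$ is $\dot U=W+6\lambda QH_Q^{-1}(QW)$.

Suppose $\Psi$ is bounded and $\int\dot U\Psi=0$ for all $W$. Then $\Psi=-6\lambda Q\psi$ with $\psi=H_Q^{-1}(Q\Psi)$, so $(H_Q+6\lambda Q^2)\psi=0$. By Lemma \ref{spec}(ii),
\begin{equation}\label{fast}
\Psi=O(e^{-ar})\quad\text{for every }a<2 .
\end{equation}
The same lemma shows that \eqref{fast} fails in each of the following three cases.

First let $\Psi=\varphi^2$, where $\varphi\ne0$ is a real threshold solution. Then some $W$ has $\int\dot U\varphi^2\ne0$, and it lowers the dimension of the kernel of the self-adjoint operator $1+(-\Delta)^{-1}U$ on $\dot H^1$. So (b) holds on an open dense set. There $J$ is locally constant.

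Next, if $\omega_1=\omega_2$, \eqref{fast} cannot hold for both $\varphi_1^2-\varphi_2^2$ and $\varphi_1\varphi_2$, since it would then hold for $\varphi_1^2+\varphi_2^2$. So some $W$ splits the eigenvalue, and the $\omega_j$ are distinct on an open dense set.

Finally, on this set let $0\ne\mu\in\mathbb Z^J$. The derivative of $\mu\cdot\omega$ is $\int\dot U\Psi$ with $\Psi=\sum\mu_j\varphi_j^2/2\omega_j$. The $\varphi_j$ have distinct decay rates, all less than $1$, so \eqref{fast} fails. Hence each level set of $\mu\cdot\omega$ is nowhere dense.
\end{proof}

We define $\mathcal G$ as the intersection, over $\lambda=\pm1$, of the residual sets in Theorem \ref{rigid} and Proposition \ref{generic}.

Let $V\in\mathcal G$, let $Q$ be stationary, and fix $j$. The harmonics of the $j$-th mode are defined by $\phi_1=\varphi_j$ and
\begin{equation}\label{harm}
(H_Q-m^2\omega_j^2)\phi_m=f_m:=3\lambda Q\sum_{a+b=m}\phi_a\phi_b+\lambda\sum_{a+b+c=m}\phi_a\phi_b\phi_c ,
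\end{equation}
for as long as there is a solution in $\Sc$. By (c) and Lemma \ref{spec}(i) the solution is unique. It exists unless $m\omega_j>1$ and $\varrho_{m\omega_j}(f_m)>0$.

\begin{prop}[Fermi's Golden Rule]\label{FGR}
The recursion stops at a finite order $m=M_j$. Thus $M_j\omega_j>1$ and
$$
\jb{\delta(B-M_j\omega_j)\Pc f_{M_j},f_{M_j}}>0 .
$$
\end{prop}
\begin{proof}
Suppose all $\phi_m$ exist, and put $c_m=\sum_{|\alpha|\le110}\|\jb x^{110}\partial^\alpha\phi_m\|_2$. Apply Lemma \ref{spec}(iii) to $\partial^\alpha\phi_m$. For large $m$ the term $U\phi_m$ is absorbed, and the extra weight on $f_m$ is absorbed by a second factor. Thus
$$
c_m\le C\Big(\sum_{a+b=m}c_ac_b+\sum_{a+b+e=m}c_ac_bc_e\Big).
$$
After increasing $C$, this holds for all $m\ge2$. So $\sum c_mz^m$ is majorized by the analytic solution of $y=c_1z+C(y^2+y^3)$ with $y(0)=0$. For small $z\ne0$, the series $Q+\sum z^me^{im\omega_jt}\phi_m$ is then a localized solution that depends on time. This contradicts Theorem \ref{rigid}.
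\end{proof}

\section{Asymptotic Behavior}\label{sec:asy}
In this section $u$ is a real solution, bounded in $\mathcal H$ for $t\ge0$.

\subsection{Limit Solutions}
Let $t_n\to\infty$, and let either $x_n=0$ or $|x_n|\to\infty$. A subsequence of $u(t+t_n,x+x_n)$ converges, weakly in $\mathcal H$ for each $t$ and strongly in $L^p_{loc}$ for $p<6$. The limit $w$ is a bounded solution of \eqref{NLKG} on $\R$, with $V$ replaced by $0$ if $|x_n|\to\infty$. Put $Z=w+iB_0^{-1}w_t$ and $F=(\Box+1)w$.

\begin{lem}
For both signs, with absolute convergence in $L^8$,
\begin{equation}\label{duh}
Z(t)=i\int_{\pm\infty}^te^{-i(t-s)B_0}B_0^{-1}F(s)\,ds .
\end{equation}
\end{lem}
\begin{proof}
We have $\|u^3\|_{W^{1,8/7}}\lesssim\|u\|_{H^1}\|u\|_{16/3}^2\lesssim1$. By \eqref{disp}, $e^{itB_0}(u+iB_0^{-1}u_t)$ has a time derivative in $L^1_tL^8_x$. So it has a weak limit in $H^1$ as $t\to\infty$. Hence $u$ satisfies Duhamel formulas from $0$ and from $+\infty$, each with a free wave as its first term. Free waves translated by $(t_n,x_n)$ tend weakly to zero. The integrals converge weakly by \eqref{disp} and dominated convergence.
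\end{proof}

\begin{lem}\label{tightlem}
Condition \eqref{tight} holds if $\lambda=-1$. It also holds if $\lambda=1$, $H_0>0$ and \eqref{well} is satisfied.
\end{lem}
\begin{proof}
Summing over unit cubes $I$ gives $\|u\|_{L^4(\cup I)}^4\lesssim\|u\|_{H^1}^2\sup_I\|u\|_{L^4(I)}^2$. So if \eqref{tight} fails, there is a limit $w\ne0$ with $|x_n|\to\infty$.

Theorem \ref{free} applies to $w$. This is clear for $\lambda=-1$. For $\lambda=1$, write $u(t_n)=w(0,\cdot-x_n)+y_n$, and likewise for the time derivative. By the Brezis--Lieb lemma, the energy and $\|\cdot\|_4^4$ split up to $o(1)$. By \eqref{coercive}, $\|w(0)\|_4^4<4d$ and $\|y_n\|_4^4<4d$ for large $n$. So $y_n$ has nonnegative energy, and the energy of $w$ is less than $d$. Finally, translating test functions to infinity shows that $d$ is at most its value for $V=0$.

By \eqref{duh}, $e^{itB_0}Z(t)\to0$ in $L^8$. So the free wave to which $w$ scatters is zero. Then $w$ has zero energy, and $w=0$. This is a contradiction.
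\end{proof}

\subsection{Localization}
\begin{prop}\label{localized}
If \eqref{tight} holds, every limit $w$ with $x_n=0$ is localized.
\end{prop}
\begin{proof}
All norms include a supremum over $t\in\R$, and $\delta>0$ is arbitrarily small.

\textbf{(Step 1: an exterior estimate.)} Let $\chi_R$ be a rescaled cutoff, equal to $0$ for $r\le R/20$ and to $1$ for $r\ge R/10$. We claim that for $R\ge1$
\begin{equation}\label{ext}
\|\partial^\alpha w\|_{L^8(r\ge R)}\lesssim R^{-9/8-|\alpha|+\delta}+\|\partial^\alpha(\chi_RF)\|_{W^{1,8/7}} .
\end{equation}
Let $K=R^{-1+\delta'}$ with $\delta'>0$ small. By Bernstein's inequality, $\partial^\alpha\chi(|D|/K)Z$ is $O(K^{9/8+|\alpha|})$ in $L^8$. Split the remaining frequencies into finitely many cones $|\xi/|\xi|-e|\le1/10$, $e\in S^2$. The multipliers are bounded on $L^8$, uniformly in $K$.

For a given cone and a given $x$, choose the sign in \eqref{duh} for which $(t-s)\,x\cdot e\le0$. The part $\chi_RF$ is estimated by \eqref{disp}. The part $(1-\chi_R)F$ is bounded in $L^1$ and supported in $|y|\le R/10$. For it, the phase of the kernel has gradient
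$$
\big|x-y-(t-s)\xi/\jb\xi\big|\gtrsim|x|+|t-s||\xi|/\jb\xi .
$$
Integration by parts bounds the kernel by $C_m(K|x|+K^2|t-s|)^{-m}$ for every $m$. Its contribution is $O(R^{-\infty})$, and \eqref{ext} follows.

\textbf{(Step 2: decay.)} Let $A(R)=\|w\|_{L^8(r\ge R)}$. For $\alpha=0$ the last term of \eqref{ext} is $\lesssim\|w\|^2_{L^{16/3}(r\ge R/20)}+R^{-2}$. By \eqref{tight} and interpolation with $L^6$, it tends to zero. So $A(R)\to0$. Interpolating instead between $L^2$ and $L^8$ gives
$$
A(R)\lesssim R^{-9/8+\delta}+A(R/20)^{5/3}.
$$
Hence $A(R)\lesssim R^{-9/8+\delta}$.

\textbf{(Step 3: smoothness.)} Let $\sigma=1.1$. Suppose $\jb x^{-\sigma}Z\in H^{s+3/4}$; this is true for $s=1/4$. The fractional Leibniz rule gives $\|g^3\|_{H^s}\lesssim\|g\|_8^2\|g\|_{H^{s+3/4}}$. Apply it to $w$ cut off to dyadic shells. Since $2\sigma<9/4$, Step 2 yields $\jb x^\sigma F\in H^s$. By \eqref{local} and \eqref{duh}, $\jb x^{-\sigma}Z\in H^{s+1}$.

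So this holds for every $s$. Interpolating with the energy bound, all spatial derivatives of $w$ and $w_t$ are $O(\jb x^\delta)$. By the equation, so are all space-time derivatives.

\textbf{(Step 4: decay of derivatives.)} Let $a_j$ be the supremum of the $a$ with $\|\nabla^jw\|_{L^8(r\ge R)}=O(R^{-a})$. Then $a_0\ge9/8$, and $a_{j+1}\ge a_j$ by Step 3 and interpolation. Assume $a_i\ge9/8+i$ for $i<j$.

On a shell $r\approx R$, the $L^{8/7}$ norm of a triple product is at most $CR^{3/2}$ times the product of the $L^8$ norms. Consider the last term of \eqref{ext} with $|\alpha|=j$. Products in which every factor has fewer than $j$ derivatives decay with exponent at least $j+15/8-\delta$. The others decay with exponent at least $a_j+3/4-\delta$. Thus $a_j\ge\min(9/8+j,a_j+3/4)$, and $a_j\ge9/8+j$.

The rescaled Sobolev inequality gives $|\nabla^jw|\lesssim\jb x^{-3/2-j+\delta}$. Interpolation in $t$ with Step 3 gives the same bound for all time derivatives. This implies \eqref{loc}.
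\end{proof}

\begin{cor}\label{conv}
Let $V\in\mathcal G$ and assume \eqref{tight}. There is a stationary state $Q$ such that $(u,u_t)\rightharpoonup(Q,0)$ in $\mathcal H$ and $u\to Q$ in $L^4$ as $t\to\infty$.
\end{cor}
\begin{proof}
The set of weak limit points is compact and connected in the weak topology, which is metrizable on bounded sets. By Proposition \ref{localized} and Theorem \ref{rigid} it consists of pairs $(Q,0)$. By (a), stationary states are isolated in $H^1$, so they are countable. A countable connected metric space is a point. The $L^4$ convergence follows from \eqref{tight}.
\end{proof}

\section{Radiation Damping near a Stationary State}\label{sec:damp}
\begin{prop}\label{damp}
In the situation of Corollary \ref{conv}, \eqref{resolution} holds as $t\to+\infty$.
\end{prop}

Write $H=H_Q$ and $v=u-Q$. Then $v_{tt}+Hv=\mathcal N(v):=\lambda(3Qv^2+v^3)$. The energy of $v$ need not be small, and the lowest resonant harmonics need not radiate. So the theorem of \cite{BC} does not apply, and we give a direct proof.

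\subsection{Isolation of the Resonant Terms}
Let $M=\max M_j$. If $J=0$, all terms involving $z$ below are absent. For $|\nu|>1$ fix an algebraic complement $X_{|\nu|}$ of $(H-\nu^2)\Sc$ in $\Sc$. By Lemma \ref{spec}(i), $\varrho_{|\nu|}$ is positive definite on its complexification.

We construct a real-valued polynomial in $z\in\mathbb C^J$,
$$
\Phi(z)=\sum_j(z_j+\bar z_j)\varphi_j+\sum_{2\le|\alpha|+|\alpha'|\le M}z^\alpha\bar z^{\alpha'}\phi_{\alpha\alpha'},\qquad\phi_{\alpha\alpha'}=\phi_{\alpha'\alpha}\in\Sc,
$$
and real polynomials $\Omega_j=\omega_j+O(|z|^2)$ in $|z_1|^2,\dots,|z_J|^2$. Let $\mathcal D$ be the derivative along the flow $\dot z_j=i\Omega_jz_j$. We require
\begin{equation}\label{profile}
\mathcal D^2\Phi+H\Phi-\mathcal N(\Phi)=G+\mathcal R,\qquad G=\sum_{|\mu\cdot\omega|>1}G_\mu,\qquad G_\mu=\sum_{\alpha-\alpha'=\mu}z^\alpha\bar z^{\alpha'}g_{\alpha\alpha'} .
\end{equation}
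Here $g_{\alpha\alpha'}\in X_{|\mu\cdot\omega|}$, $G$ has degrees between $2$ and $M$, and $\mathcal R=O(|z|^{M+1})$ is a polynomial with coefficients in $\Sc$.

Proceed by induction on the degree. With $\nu=(\alpha-\alpha')\cdot\omega$, the coefficient of $z^\alpha\bar z^{\alpha'}$ reads $(H-\nu^2)\phi_{\alpha\alpha'}=f_{\alpha\alpha'}+g_{\alpha\alpha'}$, where $f_{\alpha\alpha'}\in\Sc$ is already known. If $|\nu|>1$, this determines $g_{\alpha\alpha'}$ and $\phi_{\alpha\alpha'}$. If $\alpha-\alpha'$ is plus or minus the $j$-th unit vector, the right side also contains $2\omega_j\varphi_j$ times a new coefficient of $\Omega_j$. We choose that coefficient to make the right side orthogonal to $\varphi_j$. In all other cases $H-\nu^2$ is invertible on $\Sc$, by (a) and (c).

For the pure powers $z_j^m$ with $m\le M_j$, the sources are the $f_m$ of \eqref{harm}. By Proposition \ref{FGR}, one of the $G_\mu$ therefore equals $z_j^{M_j}(g+O(|z|^2))$ with $g\ne0$. Hence, for small $z$,
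\begin{equation}\label{lower}
|z|^M\lesssim\Gamma(z):=\sum_\mu\|G_\mu(z)\|_2 .
\end{equation}

\subsection{Error Estimates}
Let $\Psi=\mathcal D\Phi$. By the inverse function theorem, for $t\ge T_0$ we can write
$$
(v,v_t)=(\Phi(z),\Psi(z))+(\eta,\pi),\qquad\eta,\pi\perp\varphi_1,\dots,\varphi_J .
$$
By Corollary \ref{conv}, $\delta:=\sup_{t\ge T_0}(|z|+\|\eta\|_4)$ tends to zero as $T_0\to\infty$. Put $e_j=\dot z_j-i\Omega_jz_j$. By \eqref{profile},
\begin{equation}\label{eta}
\begin{aligned}
\eta_t&=\pi-d\Phi(z)e,\\
\pi_t&=-H\eta-G-\mathcal R-d\Psi(z)e+\lambda(b_1\eta+b_2\eta^2+\eta^3),
\end{aligned}
\end{equation}
where $b_1=6Q\Phi+3\Phi^2$ and $b_2=3(Q+\Phi)$. Let $\sigma(t)=\|\eta\|_8+\|\jb x^{-2}\eta\|_{H^1}$. H\"older's inequality gives
$$
\|b_1\eta+b_2\eta^2\|_{W^{1,8/7}}+\|\jb x^2(b_1\eta+b_2\eta^2)\|_2\lesssim\delta\sigma,\qquad\|\eta^3\|_2\le\|\eta\|_4\|\eta\|_8^2\le\delta\sigma^2 .
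$$
Also $\jb{\eta^3,\phi}=O(\delta\sigma)$ for $\phi\in\Sc$, and $\mathcal R=O(\delta\Gamma)$ by \eqref{lower}. Pairing \eqref{eta} with the $\varphi_j$ gives $|e|\lesssim\Gamma+\delta\sigma$. Moreover $\Pc d\Phi$ and $\Pc d\Psi$ are $O(\delta)$. Hence $f=B\Pc\eta+i\Pc\pi$ is bounded in $L^2$ and solves
\begin{equation}\label{f}
f_t=-iBf-i\Pc G+\Pc h+i\lambda\Pc\eta^3,\qquad\|h\|_{W^{1,8/7}}\lesssim\delta(\Gamma+\sigma).
\end{equation}

For $T>T_0$ let $\mathcal X=\|\sigma\|_{L^2(T_0,T)}$ and $\mathcal Y=\|\Gamma\|_{L^2(T_0,T)}$. They are finite and continuous in $T$, since $u\in L^2_{loc}L^8$ by \eqref{str}. Put $\mathcal E=1+\delta(\mathcal Y+\mathcal X+\mathcal X^2)$. Constants below do not depend on $T_0$ or $T$.

\begin{lem}\label{X}
$\mathcal X\lesssim\mathcal Y+\mathcal E$.
\end{lem}
\begin{proof}
By \eqref{disp}, \eqref{str} and \eqref{f}, $\|\Pc\eta\|_{L^2L^8}\lesssim\mathcal Y+\mathcal E$.

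Suppose $H\psi=-\kappa^2\psi$ with $\kappa>0$. The bounded functions $y_\pm=\jb{\pi\pm\kappa\eta,\psi}$ satisfy $\dot y_\pm=\pm\kappa y_\pm+O(\Gamma+\delta\sigma)$. Integrate $y_+$ from $T$ and $y_-$ from $T_0$. This gives the same bound for their $L^2_t$ norms. Thus $\|\eta\|_{L^2L^8}\lesssim\mathcal Y+\mathcal E$.

Now regard \eqref{eta} as the free system, with $U\eta$ among the sources. The term $\eta^3$ is $O(\mathcal E)$ in $L^1_tL^2_x$. All other sources are $O(\mathcal Y+\mathcal E)$ in $L^2_t(\jb x^{-2}\mathcal H)$. So \eqref{local} bounds $\jb x^{-2}\eta$ in $L^2_tH^1$.
\end{proof}

The next lemma expresses that only finitely much energy can be radiated.

\begin{lem}\label{Y}
$\mathcal Y\lesssim\mathcal E$.
\end{lem}
\begin{proof}
Let $\hat G(\nu)=\int_{T_0}^Te^{is\nu}G(z(s))\,ds$. It takes values in a fixed finite dimensional space. Since $f$ is bounded, \eqref{f} and \eqref{str} give
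\begin{equation}\label{flux}
\int_1^\infty\varrho_\nu(\hat G(\nu))\,d\nu=\Big\|\int_{T_0}^Te^{isB}\Pc G\,ds\Big\|_2^2\lesssim\mathcal E^2 .
\end{equation}
The numbers $\nu_\mu=-\mu\cdot\omega$ are distinct by (c). Choose disjoint small intervals $I_\mu$ centered at them. We have
$$
(\partial_t+i\nu_\mu)G_\mu=i\mu\cdot(\Omega-\omega)G_\mu+dG_\mu\,e=O\big(\delta(\Gamma+\sigma)\big).
$$
Integration by parts and Plancherel's theorem give $\|\hat G_\mu\|_{L^2(\R\setminus I_\mu)}\lesssim\mathcal E$.

If $\nu_\mu>1$ and $I_\mu$ is small enough, $\varrho_\nu$ is uniformly positive on the span of the coefficients of $G_\mu$ for $\nu\in I_\mu$. Then \eqref{flux} and the bound just proved for the other indices give $\|\hat G_\mu\|_{L^2(I_\mu)}\lesssim\mathcal E$. Since $G_{-\mu}=\overline{G_\mu}$, Plancherel's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{damp}]
By Lemmas \ref{X} and \ref{Y},
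$$
\mathcal X+\mathcal Y\le C+C\delta(\mathcal X+\mathcal Y+\mathcal X^2).
$$
Take $T_0$ large. A continuity argument bounds $\mathcal X+\mathcal Y$ uniformly in $T$. So $(\eta,\pi)$ solves the free system on $[T_0,\infty)$ with a source in $L^2_t(\jb x^{-2}\mathcal H)+L^1_t\mathcal H$. By the dual of the second estimate in \eqref{local}, it is asymptotic in $\mathcal H$ to a free wave. Since $z\to0$, \eqref{resolution} follows. By \eqref{lower}, we also have $z\in L^{2M}(T_0,\infty)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Let $V\in\mathcal G$. A bounded solution satisfying \eqref{tight} has the resolution \eqref{resolution} as $t\to+\infty$, by Corollary \ref{conv} and Proposition \ref{damp}. Conversely, \eqref{resolution} implies boundedness and \eqref{tight}, because free waves tend to zero in $L^4$. This proves (ii). If $\lambda=-1$, every solution is bounded, and it satisfies \eqref{tight} by Lemma \ref{tightlem}. With time reversal this proves (i). \qed

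\begin{proof}[Proof of Corollary \ref{cor}]
A stationary state satisfies $\jb{H_0Q,Q}=\lambda\|Q\|_4^4$. If $\lambda=-1$, this forces $Q=0$. If $\lambda=1$, it forces $Q=0$ or $\|Q\|_4^4\ge4d$. Under \eqref{well}, Lemma \ref{tightlem} and Theorem \ref{main}(ii) apply in both time directions. By \eqref{coercive}, $\|Q_\pm\|_4^4\le4E(u)<4d$. Hence $Q_\pm=0$.
\end{proof}

\appendix
\section{Bessel Function Estimates}
Let $\ell\ge1$ and $N=\ell+\frac12$. Put $j(x)=\sqrt{\pi x/2}\,J_N(x)$ and $h(x)=i\sqrt{\pi x/2}\,H^{(1)}_N(x)$. Then $j'h-jh'=1$, and $j=\operatorname{Im}h$ for $x>0$. All constants are independent of $\ell$.

Poisson's integral and the finite formula for $h$ give, for complex $x$,
\begin{equation}\label{B0}
|j(x)|\le\frac{e^{|x|}|x|^{\ell+1}}{(2\ell+1)!!},\qquad|h(x)|\le e^{2|x|}(2\ell-1)!!\,|x|^{-\ell}.
\end{equation}
For $x>0$, $|h|^2=1+\sum_{i=1}^\ell c_ix^{-2i}$ with $c_i>0$. Hence $|h|\ge1$ and
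\begin{equation}\label{B1}
s\mapsto\log|h(e^s)|\quad\text{is convex, with slope in }[-\ell,0].
\end{equation}
Olver's uniform expansions \cite[Chapter 11, \S10]{Ol} give, for $0<s\le1$,
$$
|j(Ns)|\lesssim\frac{s^{1/2}e^{-N\zeta(s)}}{(1-s+N^{-2/3})^{1/4}},\qquad|h(Ns)|\approx\frac{s^{1/2}e^{N\zeta(s)}}{(1-s+N^{-2/3})^{1/4}} .
$$
For $x\ge N$ we have $|j|\le|h|\le|h(N)|\lesssim N^{1/6}$. Since $se^{\zeta(s)}\approx1$ on $(0,1]$,
\begin{equation}\label{B3}
e^{\ell\zeta(s)}\lesssim|h(Ns)|\lesssim N^{1/6}e^{\ell\zeta(s)}\qquad(s>0),
\end{equation}
and the factor $N^{1/6}$ can be dropped for $s\le1/2$.

Let $p(x)=x/N$ for $x\le N/2$ and $p(x)=N^{1/3}$ for $x>N/2$. Then
\begin{equation}\label{B2}
|jh|\lesssim p(x),\qquad|xh'|\le(N+x)|h|,\qquad|xj'h|\lesssim(N+x)p(x).
\end{equation}
The first bound follows from the expansions. The second follows from $h'/h=|h|'/|h|+i|h|^{-2}$. The third then follows from the Wronskian.

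For $\kappa>0$, the function $G(i\kappa)=\sqrt{r\rho}\,I_N(\kappa r_<)K_N(\kappa r_>)$ is the Laplace transform in $\kappa^2$ of a positive heat kernel. Hence $|\kappa\partial_\kappa G(i\kappa)|\lesssim G(i\kappa/2)$. Also $x^{-N}I_N(x)$ is increasing, and $I_NK_N(x)\le\min(1/2N,1/2x)$ by comparison with the cases $\kappa=0$ and $\ell=0$. Therefore
\begin{equation}\label{B4}
|G(i\kappa)|+|\kappa\partial_\kappa G(i\kappa)|\lesssim G(0)\min\big(1,N/(\kappa r_>)\big).
\end{equation}

Finally, let $q_\ell$ be the probability density on $[-1,1]$ proportional to $(1-s^2)^\ell$. Then
\begin{equation}\label{B5}
\mathcal J_\ell(x):=(2\ell+1)!!\,x^{-\ell-1}j(x)=\int\cos(xs)\,q_\ell(s)\,ds .
\end{equation}
We have $\int s^2q_\ell=1/(2\ell+3)$ and $\int|(sq_\ell)'|\le2$. With the bounds on $j$ and $h'$ for $x\ge N$, this gives
\begin{equation}\label{B6}
\begin{aligned}
|\mathcal J_\ell-1|+|x\mathcal J_\ell'|&\lesssim\min(1,x^2/\ell)&&(x>0),\\
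|\mathcal J_\ell|+|x\mathcal J_\ell'|&\le(C\ell/x)^\ell&&(x\ge N).
\end{aligned}
\end{equation}

\end{document}
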